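\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{cit}[theorem]{Citation}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{mainthm}{Theorem~\ref{thrm:main}}
\newtheorem*{maincor}{Corollary~\ref{cor:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vN}{\mathcal{L}}
\newcommand{\Can}{\mathfrak{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\II}{II}
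\numberwithin{equation}{section}

\begin{document}

\title{W$^*$-superrigidity of the Brin--Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $n\ge2$ the Brin--Thompson group $nV$ is determined, among all countable groups, by its von Neumann algebra. In fact every isomorphism from $\vN(nV)$ onto an amplification of a group factor comes from a group isomorphism and a unitary conjugation. Hence these finitely presented simple groups satisfy Connes' rigidity conjecture, and the factors $\vN(nV)$ are pairwise non-isomorphic, have trivial fundamental group, and have outer automorphism group $\Out(nV)$. The source of the rigidity is a cloning relation, which makes a copy of Thompson's group $V$ conjugate to its own diagonal double.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

The purpose of this paper is to show that a standard family of Thompson-like groups can be recovered completely from their von Neumann algebras. The family consists of Brin's higher dimensional Thompson groups $nV$ \cite{brin04}, which act by prefix replacements on a product of $n$ Cantor sets. They are simple \cite{brin10}, of type $\mathrm{F}_\infty$ \cite{fmwz}, and pairwise non-isomorphic \cite{bleak}, and $1V$ is Thompson's group $V$.

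Work on the von Neumann algebras of Thompson-like groups has mostly concerned their internal structure. Jolissaint \cite{jolissaint} showed that $\vN(F)$ is McDuff, and Haagerup--Olesen \cite{haagerup} that $T$ and $V$ are not inner amenable. Bashwinger--Zaremsky \cite{bz} and Bashwinger \cite{bash} gave criteria for the groups built from cloning systems \cite{witzel} to yield type $\II_1$ factors and McDuff factors. Primeness was proved for the Higman--Thompson groups $T_d$ and $V_d$ by de~Santiago--DeBonis--Khan \cite{sdk}, and for related groups in \cite{bd}. These results leave open how much of the group the factor remembers.

In general it may remember very little, as the isomorphism of the free group factors shows \cite{oai_free}. At the other extreme, a group $G$ is \emph{W$^*$-superrigid} if $\vN(G)\cong\vN(\Lambda)$ forces $G\cong\Lambda$. The first examples are due to Ioana--Popa--Vaes \cite{ipv}. Connes conjectured that all ICC groups with property (T) are W$^*$-superrigid. This is false in general (see \cite{zhou} and the account in \cite{cfs}), but true for certain wreath-like products \cite{cios} and for property (T) lattices \cite{oai_lattice}. Chifan--Flood--Suzuki \cite{cfs} recently proved W$^*$-superrigidity for mapping class groups of closed surfaces of genus at least three. Our main result is the following.

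\begin{mainthm}
Let $n\ge2$, let $\Lambda$ be a countable ICC group, let $t>0$, and let $\alpha\colon\vN(nV)\to\vN(\Lambda)^t$ be a $*$-isomorphism. Then $t=1$, and there are a group isomorphism $\delta\colon nV\to\Lambda$ and a unitary $w\in\vN(\Lambda)$ with $\alpha(g)=w\delta(g)w^*$ for all $g\in nV$. In particular $nV$ is W$^*$-superrigid.
\end{mainthm}

This classifies the factors and computes their symmetries:

\begin{maincor}
No two of the factors $\vN(nV)$, $n\ge1$, are stably isomorphic. For $n\ge2$, the fundamental group of $\vN(nV)$ is trivial, $\Out(\vN(nV))\cong\Out(V)\wr S_n$, and any countable group with the same reduced C$^*$-algebra as $nV$ is isomorphic to $nV$.
\end{maincor}

The reason for the rigidity is the diagonal cloning map $q\mapsto(q,q)$, as in \cite[Subsection~3.2]{bz}. Let $q\in V$ act on one coordinate of a small box, and cut the box in half along another coordinate. This writes $q$ as a product of two commuting conjugates of itself, with conjugators independent of $q$. If the two factors behaved independently with respect to $\Lambda$, then the number of $\Lambda$-Fourier coefficients needed to approximate $\alpha(q)$ would be comparable to its own square, and hence bounded.

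To make this work we must find the subgroups of small support inside the factor. Consider an irreducible homomorphism $\theta$ from $nV$ to the unitary group of a factor $N_0\otimes\vN(nV)$. We first show that $\theta$ can be conjugated so that its generators are approximated extremely well by elements of small word length (Theorem~\ref{thrm:approx}). We then deduce that $\theta$ takes subgroups of proper support into subalgebras of proper support, in the sense of Popa's intertwining \cite{popa} (Theorem~\ref{thrm:local}). The latter is an operator algebraic counterpart of Matte Bon's results on homomorphisms between these groups \cite{mattebon}, although the proof is different.

We use property (T) throughout. Sauer--Schesler \cite{ss} proved it for $nV$ with $n$ large. Since we need it for all $n\ge2$, we include a proof (Proposition~\ref{prop:T}), which a reader interested only in large $n$ can skip.

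Sections~\ref{sec:vN} and~\ref{sec:nV} contain background on group von Neumann algebras and on $nV$. In Section~\ref{sec:paths} we construct certain random paths in $nV$, and in Section~\ref{sec:approx} we use them to prove Theorem~\ref{thrm:approx}. Theorem~\ref{thrm:local} is proved in Section~\ref{sec:local}. Section~\ref{sec:cloning} carries out the cloning argument, Section~\ref{sec:main} proves the main results, and Section~\ref{sec:questions} lists some questions.

\section{Group von Neumann algebras}\label{sec:vN}

All groups are countable. We identify each $h\in\Lambda$ with the corresponding unitary in $\vN(\Lambda)$, so that $x\in\vN(\Lambda)$ has a Fourier expansion $\sum_h\widehat x(h)h$. The tracial state of a type $\II_1$ factor $N$ is denoted $\tau$. For matrices over $N$ we use the unnormalized trace $\Tr$ and the norm $\|x\|_2^2=\Tr(x^*x)$. The \emph{amplification} $N^t$ is $pM_r(N)p$, where $p$ is a projection with $\Tr(p)=t$.

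A homomorphism into the unitary group of $N$ is \emph{irreducible} if only scalars in $N$ commute with its image. A subgroup $K\le\Lambda$ is \emph{relatively ICC} if every non-trivial element of $\Lambda$ has infinitely many $K$-conjugates. In that case only scalars in $L^1(\vN(\Lambda))$ commute with $K$. The \emph{comultiplications}
\[
\Delta(h)=h\otimes h,\qquad \Delta_3(h)=h\otimes h\otimes h
\]
extend to embeddings of $\vN(\Lambda)$ into its tensor powers, and we apply them to matrices entrywise. For $\Lambda$ ICC their images have trivial relative commutant. Our use of them follows \cite{ipv}, which also supplies the last step of the proof.

\begin{cit}\cite[Theorem~3.1]{ipv}\label{cit:ipv}
Let $G$ and $\Lambda$ be ICC groups and $\alpha\colon\vN(G)\to\vN(\Lambda)$ an isomorphism. Suppose there is $c>0$ such that each $\alpha(g)$, $g\in G$, has a Fourier coefficient of modulus at least $c$. Then $\alpha(g)=\chi(g)w\delta(g)w^*$ for a character $\chi$, a unitary $w$, and an isomorphism $\delta\colon G\to\Lambda$.
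\end{cit}

\begin{definition}[Sparse, bounded rank]
A norm bounded subset of $M_r(\vN(\Lambda))$ is \emph{sparse} if for each $\varepsilon>0$ there is $k$ such that each of its elements is within $\varepsilon$, in $\|\cdot\|_2$, of a matrix supported on $k$ group elements. A norm bounded subset of $M_r(N_1\otimes N_2)$ has \emph{bounded rank} if in the same sense its entries are uniformly approximable by sums of boundedly many elementary tensors.
\end{definition}

\begin{lemma}\label{lem:sparse}
A product of two sparse sets is sparse. Bounded rank is preserved under multiplication by fixed matrices. If $\Delta(\mathcal X)$ or $\Delta_3(\mathcal X)$ has bounded rank, with respect to the splitting after the first tensor factor, then $\mathcal X$ is sparse.
\end{lemma}

\begin{proof}
To approximate $xy$, first replace $x$ by an approximant $x_0$ supported on $k$ elements. Since $\|x_0\|$ is bounded in terms of $k$, we can then replace $y$ by a sufficiently good approximant. The second statement is proved in the same way. For the third, $\sum\widehat x(h)h\otimes h$ is a singular value decomposition, so its best approximation by $k$ elementary tensors keeps the $k$ largest terms. The same holds for $\Delta_3$.
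\end{proof}

\section{Brin--Thompson groups}\label{sec:nV}

Fix $n\ge2$, and let $\Can=\{0,1\}^{\mathbb N}$ and $X=\Can^n$. A \emph{brick} is a set $w_1\Can\times\dots\times w_n\Can$, where the $w_i$ are finite words. Its \emph{depth} is $\max|w_i|$, and it is an \emph{$m$-brick} if all $|w_i|=m$. Replacing prefixes gives a \emph{canonical} homeomorphism between any two bricks. We write $[w]=w\Can\times\Can^{n-1}$.

\begin{definition}[Brin--Thompson group]
The group $G=nV$ consists of the homeomorphisms of $X$ that are canonical on each brick of some partition of $X$ into bricks.
\end{definition}

For $U\subseteq X$ clopen, let $G_U$ be the subgroup supported in $U$. Any two non-empty clopen sets are piecewise canonically homeomorphic. So for $U\ne\emptyset$ we have $G_U\cong G$, and $G_U$ is transitive on ordered partitions of $U$ into a given number of non-empty clopen sets. The groups $G$ and $V$ are infinite, simple, and finitely generated, so by Malcev's theorem they have no non-trivial finite dimensional representations.

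For a brick $B$ and $g\in G$, let $g^B\in G_B$ be the copy of $g$ under the canonical map $X\to B$. Let $V_j\le G$ be the copy of $V$ acting on the $j$th coordinate. If $B=B_0\sqcup B_1$ is obtained by halving in a coordinate other than $j$, then we have the \emph{cloning relation}
\begin{equation}\label{eq:clone}
q^B=q^{B_0}q^{B_1}\qquad(q\in V_j).
\end{equation}
The \emph{transposition} $(B\ B')$ exchanges two disjoint bricks canonically.

\begin{observation}\label{obs:gen}
Each $G_U$ is generated by transpositions. If $U\cap U'\ne\emptyset$ then $G_U$ and $G_{U'}$ generate $G_{U\cup U'}$. The groups $V_j^B$ generate $G$.
\end{observation}

\begin{proof}
A transposition is a product of transpositions of arbitrarily small bricks, so transpositions generate a normal subgroup of the simple group $G_U$. For the second claim, pass through a small brick in $U\cap U'$. For the third, the $V_j^B$ contain all transpositions of bricks that differ in a single coordinate. Given two small disjoint bricks, choose a third that is disjoint from both in every coordinate, and reach it from each by changing one coordinate at a time.
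\end{proof}

Fix a partition of $X$ into four bricks $A_1,\dots,A_4$. Fix a finite generating set $S$ of $G$ consisting of transpositions of bricks that each lie in some $A_i$. We write $|g|$ for word length, and $\poly(m)$ for a quantity bounded by a polynomial in $m$.

\subsection{Short elements}

\begin{lemma}\label{lem:short}
Fix a proper brick $A$ and $g\in G$.
\begin{enumerate}
\item Each proper brick of depth at most $m$ is the canonical image of $A$ under an element of length $O(m)$. Transpositions of such bricks have length $O(m)$. The same holds in $V$.
\item An element that applies an invertible affine map of $\F_2^{nm}$ to the first $m$ digits of the coordinates has length $\poly(m)$.
\item The element $\prod_{|w|=m}g^{[w]}$ has length $\poly(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose elements taking $A$ canonically onto each half of $A$ and each half of $X$. Products of $O(m)$ of these suffice. It follows that $|h^B|=O(|h|+m)$ when $B$ has depth at most $m$. Two disjoint bricks lie in opposite halves of a common brick, and the first statement, applied inside each half, conjugates their transposition to a copy of one of finitely many transpositions.

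(2) Let $\beta_{ij}\in G$ move the first digit of coordinate $i$ to the front of coordinate $j\ne i$. Conjugating by powers of $\beta_{ij}$ gives swaps of adjacent digits of length $O(m)$. So all permutations of the $nm$ digits have length $\poly(m)$, and hence so do flipping a digit and adding one digit to another. Now use Gaussian elimination.

(3) We may assume $g\in V_j^B$, where the $j$th side of $B$ is $\Can$. If $j\ne1$, the product is conjugate to $g$ by a permutation of $m+O(1)$ digits. If $j=1$, use $\beta_{12}^m$ followed by such a permutation.
\end{proof}

\subsection{Property (T) and invariant vectors}

\begin{proposition}\label{prop:T}
The group $G$ has property (T).
\end{proposition}

\begin{proof}
Suppose not. By a theorem of Mok and Korevaar--Schoen (see \cite[Appendix]{kleiner}), $G$ has an affine isometric action on a Hilbert space, with linear part $\pi$, and a non-fixed point $x$ equal to the average of the $sx$, $s\in S$. The mean of $\|gx-x\|^2$ over words of length $l$ is then a positive multiple of $l$. We contradict this by showing that $\|gx-x\|=\poly(m)$ whenever $|g|\le2^{m/4}$.

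For $s\in S$ and $H\subseteq\F_2^m$ put $s^H=\prod_{w\in H}s^{[w]}$. These elements form an elementary abelian group $E_s$. If $H$ is an affine subspace then $|s^H|=\poly(m)$ by Lemma~\ref{lem:short}. Choose a dimension uniformly at random, and then an affine subspace $H$ of that dimension. As in Valiant--Vazirani \cite{vv}, $H$ meets a given non-empty $I\subseteq\F_2^m$ in exactly one point with probability at least $1/(8m+8)$. Indeed, at density $p$ the probability is at least $p|I|-p^2|I|^2$, and we can arrange $1/4<p|I|\le1/2$ unless $|I|>2^{m-1}$, when dimension $0$ suffices. Let $v_s$ be $x$ minus the barycenter of $E_sx$. Decomposing $v_s$ under the characters of $E_s$ gives $\|v_s\|^2\le(2m+2)\E\|s^Hx-x\|^2=\poly(m)$.

Let $T_w$ be the average over $s\in S$ of the affine maps $(1+s^{[w]})/2$, and put $y_w=\prod_{w'\ne w}T_{w'}x$. Each element of $E_s$ moves $x$ by at most $2\|v_s\|$, so $\|y_w-x\|=\poly(m)$. Fix $s$ and let $Q_w=(1-\pi(s^{[w]}))/2$. The linear part of $T_w$ lies between $0$ and $1-Q_w/|S|$, and operators belonging to different $w$ commute. Therefore
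\[
\sum_w\|s^{[w]}y_w-y_w\|^2\le4\Big\langle\sum_wQ_w\prod_{w'\ne w}(1-Q_{w'}/|S|)v_s,v_s\Big\rangle\le4|S|\,\|v_s\|^2 .
\]
So some $y_w$ is moved at most $\eta=2^{-m/2}\poly(m)$ by all the $s^{[w]}$. Translating it by an element of length $O(m)$, we obtain points $y_1$ and $y_i=(A_1\ A_i)y_1$ within $\poly(m)$ of $x$, such that a fixed generating set of $G_{X\setminus A_i}$ moves $y_i$ by at most $\eta$.

Consider bricks $B$ of depth at most $d$ lying in one of $A_1,\dots,A_4$, and write $\approx$ for distance $O(d\eta)$. If $A_i$, $A_j$, $B$ are disjoint then $(A_j\ B)y_i\approx y_i$ by Lemma~\ref{lem:short}(1), so
\[
(A_j\ B)y_j\approx(A_j\ B)(A_i\ A_j)y_i=(A_i\ B)(A_j\ B)y_i\approx(A_i\ B)y_i .
\]
Call this point $y_B$. It is well defined up to $\approx$, and $\|y_B-y_i\|\le\|y_j-y_i\|+O(d\eta)$. If $s\in S$ is canonical on $B$, choose $A_i$ disjoint from $B$ and from the support of $s$ to get $sy_B\approx y_{sB}$. Given $g$ of length $l\le2^{m/4}$, take $B$ of depth $O(l)$ so small that the letters of $g$ are canonical on its successive images. Then $\|gy_B-y_{gB}\|=O(l^2\eta)=\poly(m)$, and so $\|gx-x\|=\poly(m)$.
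\end{proof}

Given a unitary representation of $G$, let $P_U$ be the projection onto the $G_U$-invariant vectors.

\begin{lemma}\label{lem:proj}
If $U\cap U'\ne\emptyset$ then $P_UP_{U'}=P_{U\cup U'}$. Consequently all the $P_U$ commute.
\end{lemma}

\begin{proof}
Assume neither set contains the other, and let $\xi$ be $G_{U'}$-invariant. For non-empty clopen $A\subseteq U\cap U'$ put $U_A=(U\setminus U')\cup A$. These sets lie in one $G_{U'}$-orbit, so $\|P_{U_A}\xi\|=\|P_U\xi\|$. As $P_{U_A}\ge P_U$, we get $P_U\xi=P_{U_A}\xi$, which is $G_{U'\setminus A}$-invariant. Using two disjoint choices of $A$ and Observation~\ref{obs:gen}, we see that $P_U\xi$ is $G_{U\cup U'}$-invariant. For disjoint sets the groups commute, so the projections do too.
\end{proof}

\section{Spread paths}\label{sec:paths}

Random elements of $G$ will always take finitely many values.

\begin{definition}[Spread]
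A random element $g$ is \emph{$\lambda$-spread} if $\|\E\pi(g)\|\le\lambda^2$ for every unitary representation $\pi$ without non-zero invariant vectors. A random sequence $g_0,\dots,g_l$ with $g_jg_{j-1}^{-1}\in S\cup\{1\}$ is a \emph{$\lambda$-spread path} if each $g_j$ is $\lambda$-spread. It \emph{joins} $a$ to $b$ if $g_0$ has the law of $a$ and $g_l$ has the law of $b$.
\end{definition}

Being spread is preserved under mixtures, and under multiplication on either side by an independent element. Paths can be concatenated by conditioning on the common endpoint. Since $G$ has no non-trivial finite dimensional representations, $\pi\otimes\overline\pi$ has no invariant vectors when $\pi$ has none. So by Cauchy--Schwarz a $\lambda$-spread element satisfies
\begin{equation}\label{eq:spread}
\E|\langle\pi(g)\xi,\eta\rangle|\le\lambda\|\xi\|\|\eta\| .
\end{equation}

\begin{proposition}\label{prop:paths}
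For every $A>0$ there are arbitrarily large $T$, and a random element $u$ with $|u|\le T$, with the following property. If $s\in S$ and $\gamma,\gamma'$ are possible values of $u$, then a $T^{-A}$-spread path of length at most $T$ joins $u$ to $u\gamma s\gamma'^{-1}$.
\end{proposition}

\begin{proof}
Let $t$ be large, $r=2^t$ and $m=t^2$. Write $a\sim b$ if $a$ is joined to $b$ by a path of length $\poly(t)$ that is $\lambda$-spread with $\lambda$ exponentially small in $t$. Spread paths can be translated on the right and concatenated, so it suffices to find $u$ of length $\poly(t)$ with $u\sim us$ for all $s\in S$.

We use two kinds of random elements. For each binary word $w$ of length $2t$, Lemma~\ref{lem:short}(1) gives an involution $\sigma_w\in V$ of length $O(t)$ exchanging $w\Can$ with its complement. For a fixed partition $\cP$ into bricks, let $x_{\cP,j}=\prod_{B\in\cP}\sigma_w^B$, where $w$ is uniformly random and $\sigma_w$ acts on coordinate $j$. A \emph{mixer} is an element $yx_{\cP,j}$, with $y$ independent of $x_{\cP,j}$ and $|y|=O(t)$. Only finitely many $\cP$ will occur.

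A \emph{sieve} is a random element $k$ of length $\poly(t)$ whose set $\Omega_k=k^{-1}[0]$ has two properties: its uniform measure is always at least $1/4$, and any fixed set meeting more than $r$ of the $m$-bricks is disjoint from it with probability $O(1/r)$. Put $c_k=k^{-1}ck$, where $c$ is an independent $t$-step lazy random walk on $G_{[0]}$.

\emph{Step 1: If $x$ is a mixer, $k$ is a sieve, and $(z,k)$, $c$, $x$ are independent, then $zc_kx$ is $\lambda$-spread with $\lambda$ exponentially small.}
Let $\pi$ have no invariant vectors. By property (T), up to an exponentially small error we must bound $\E[\pi(z)P_{\Omega_k}]\,\E\pi(x)$. Let $F$ be the join of the $P_U$, over all $U$ obtained from $X$ by deleting at most $r$ of the $m$-bricks. We claim that
\begin{equation}\label{eq:two}
\|(1-F)\E P_{\Omega_k}\|=O(1/r)\quad\text{and}\quad\|F\,\E\pi(x)\|\le2/\sqrt r .
\end{equation}
This suffices, since the first bound gives $\|\E[\pi(z)P_{\Omega_k}](1-F)\|^2=O(1/r)$.

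For the first bound, let $\chi$ be a character of the commutative C$^*$-algebra generated by the $P_U$, with $\chi(F)=0$. By Lemma~\ref{lem:proj} and compactness, there is a family of disjoint open sets such that a non-empty $U$ has $\chi(P_U)=1$ exactly when it lies in one of them. At most four of these have measure at least $1/4$. The complement of each meets more than $r$ of the $m$-bricks, because $\chi(F)=0$. Hence $\E\chi(P_{\Omega_k})=O(1/r)$.

For the second bound, condition on $y$. The $r^2$ involutions $x_w$ that are the values of $yx_{\cP,j}y^{-1}$ each exchange a set $U_w$ with its complement, where the $U_w$ partition $X$ and are unions of $m$-bricks. Now
\[
F\sum_w\pi(x_w)=\sum_wF(1-P_{U_w})\pi(x_w)+F\sum_w\pi(x_w)P_{X\setminus U_w}.
\]
We have $\sum_wF(1-P_{U_w})\le r$, and the $P_{X\setminus U_w}$ are pairwise orthogonal since $P_X=0$. As in Powers' argument \cite{powers}, Cauchy--Schwarz bounds the two sums by $r^{3/2}$ and $r$. This proves \eqref{eq:two}.

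\emph{Step 2: If $k,k'$ are jointly distributed sieves with $\Omega_k\cap\Omega_{k'}=\emptyset$, and $x$ is an independent mixer, then $c_kx\sim c_{k'}x$.}
Use independent walks for the two sieves. Multiplying on the left one letter at a time, Step~1 gives $c_kx\sim c_{k'}c_kx=c_kc_{k'}x\sim c_{k'}x$.

\emph{Step 3: There is a sieve $k$ with $c_kx\sim c_ksx$ for all mixers $x$ and all $s\in S$.}
Let $\phi,\psi\colon\F_2^{nm}\to\F_2$ be independent uniformly random affine functions of the first $m$ digits of the coordinates. Let $\Omega$ be the set where digit $m+1$ of the first coordinate equals $\phi$, and $\Theta$ the set where its digit $2m+1$ equals $\psi$. We claim that for $s\in S\cup\{1\}$ each of
\begin{equation}\label{eq:chain}
s\Omega,\qquad\Theta\setminus s\Omega,\qquad X\setminus\Theta
\end{equation}
is the set of a sieve. Their measures are $1/2$, $1/4$, $1/2$. Among $r$ points in distinct $m$-bricks, a fixed proportion also have their $s$-images in distinct $m$-bricks. For each set in \eqref{eq:chain}, the events that these points belong to it are pairwise independent, so Chebyshev's inequality gives the bound $O(1/r)$. Let $k_\phi$ and $k_\psi$ add $\phi$ and $\psi$ to the digits just named. The elements $sk_\phi s$, $sk_\phi sk_\psi$, and $k_\psi$ respectively carry the three sets to sets that, on each brick of a fixed partition, are defined by prescribing one or two digits. By Lemma~\ref{lem:short}(2), applied also inside these bricks, each set is carried to $[0]$ by an element of length $\poly(t)$. This proves the claim.

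Let $k$ be the sieve for $\Omega$, and use $ks$ for $s\Omega$. Consecutive sets in \eqref{eq:chain} are disjoint and the last does not depend on $s$, so Step~2 gives $c_{ks}x\sim c_kx$ for every mixer $x$. Hence $c_kx\sim sc_kx=c_{ks}sx\sim c_ksx$.

\emph{Step 4.}
Iterating Step~3 gives $c_kx\sim c_kyx$ for any independent $y$ of length $O(t)$. Independent copies of $x_{\cP,i}$ and $x_{\cP,j}$ commute for $i\ne j$, so $c_kx_{\cP,i}\sim c_kx_{\cP,j}$. By \eqref{eq:clone}, halving a brick of $\cP$ in coordinate $i$ does not change $x_{\cP,j}$. So $u=c_kx_{\{X\},1}$ satisfies $u\sim c_kx_{\cP,1}$ whenever $\cP$ arises from $\{X\}$ by repeated halving. Each $s\in S$ transposes two bricks of such a $\cP$, and then commutes with $x_{\cP,1}$. Thus $u\sim c_kx_{\cP,1}\sim c_ksx_{\cP,1}=c_kx_{\cP,1}s\sim us$.
\end{proof}

\section{Approximation by short elements}\label{sec:approx}

In this section and the next, $N_0$ is a type $\II_1$ factor, $N=N_0\otimes\vN(G)$, and $\theta$ is an irreducible homomorphism from $G$ to the unitary group of $N$. Thus \eqref{eq:spread} applies to conjugation by $\theta$ on $L^2(N)\ominus\C$. A matrix over $N$ has \emph{degree at most $L$} if its entries lie in the span of the $N_0\otimes g$ with $|g|\le L$. Let $P_L$ be the orthogonal projection onto the closure of these matrices.

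\begin{theorem}\label{thrm:approx}
For every $B>0$ there are arbitrarily large $L$ with the following property. There exist an isometry $W\in M_{r,1}(N)$ with $\|P_LW\|_2\ge1/2$, and self-adjoint contractions $a_s\in M_r(N)$ of degree at most $L$, such that
\[
\|a_sW-W\theta(s)\|_2\le L^{-B}\qquad(s\in S).
\]
\end{theorem}

We start from a crude approximation and repeatedly average it over spread paths, in the spirit of self-correction \cite{blr}.

\begin{definition}[Model]
An \emph{$(\varepsilon,d,\kappa,L)$-model} consists of an isometry $W\in M_{r,1}(N)$, for some $r$, and self-adjoint $b_s\in M_r(N)$ of degree at most $L$, such that
\[
\|b_sW-W\theta(s)\|_2\le\varepsilon,\quad\|b_s\|\le1+d,\quad\|b_s\|_2\le1+\kappa,\quad\|W-P_LW\|_2\le\kappa .
\]
\end{definition}

\begin{lemma}\label{lem:round}
For every $A>0$ there are $R\ge2$ and $\kappa_0>0$ such that, if an $(\varepsilon,d,\kappa,L)$-model exists with $\varepsilon\le d\le\kappa\le\kappa_0$, then so does an $(R^{-A}\varepsilon,Rd,\kappa+Rd,RL)$-model.
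\end{lemma}

\begin{proof}
Take $T$ large and $u$ as in Proposition~\ref{prop:paths}, with spread $\lambda=T^{-4A-8}$, and let $\mu$ be the law of $u$. Implied constants will not depend on $T$, and $\kappa_0$ will be small in terms of $T$. Divide $b_s$ by the real number $\tau(\theta(s)W^*b_sW)$. This changes $\varepsilon,d,\kappa$ by $O(\varepsilon)$, and afterwards
\[
\eta_s=b_sW\theta(s)-W\quad\text{satisfies}\quad\tau(W^*\eta_s)=0,
\]
while $\|b_s-W\theta(s)W^*\|_2^2=\|b_s\|_2^2-1=O(\kappa)$. For a non-empty word $w$ of length at most $3T$, the corresponding product $b_w$ therefore satisfies
\begin{equation}\label{eq:words}
\begin{gathered}
\|b_w\|\le1+O(Td)\le2,\qquad\|b_w\|_2\le1+\kappa+O(Td),\\
\|b_wW-W\theta(w)\|_2=O(T\varepsilon),\qquad\|b_w-W\theta(w)W^*\|_2\le\lambda .
\end{gathered}
\end{equation}

\emph{Step 1: An averaging estimate.} Let $\eta\in M_{r,1}(N)$ satisfy $\tau(W^*\eta)=0$. Let $g$ be $\lambda$-spread, let $f\in G$ be fixed, let $w$ be a random word as above representing $fg^{-1}$, and let $\mathcal E$ be any event. We claim that
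\begin{equation}\label{eq:average}
\|\E[1_{\mathcal E}\,b_w\eta\,\theta(g)]\|_2=O(\lambda^{1/4})\|\eta\|_2 .
\end{equation}
Assume $\|\eta\|_2=1$. Cutting the spectrum of $|\eta|$ at $\lambda^{-1/2}$ gives $\eta=\eta'+\eta''$ with $\|\eta'\|\le\lambda^{-1/2}$ and $\|\eta''\|_1\le\lambda^{1/2}$. For $\eta'$, replacing $b_w$ by $W\theta(fg^{-1})W^*$ costs at most $\lambda^{1/2}$. What remains is $W\theta(f)\E[1_{\mathcal E}\theta(g)^*W^*\eta'\theta(g)]$, whose norm is at most $|\tau(W^*\eta')|+\lambda\le2\lambda^{1/2}$ by \eqref{eq:spread}. For $\eta''$, take a column $y$ with $\|y\|_2=1$. Polar decomposition and H\"older's inequality give
\[
|\tau(y^*b_w\eta''\theta(g))|\le2\big\|\,|\eta''|\theta(g)|y|\,\big\|_1\le2\,\tau\big(\theta(g)^*|\eta''|\theta(g)|y|\big)^{1/2}.
\]
By \eqref{eq:spread} the mean of the right side is at most $2(\|\eta''\|_1+\lambda)^{1/2}$. This proves \eqref{eq:average}.

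\emph{Step 2: The new operators.} For each value $\gamma$ of $u$ fix a non-empty word of length at most $T$, and let $b_\gamma$ be the corresponding product. Given $s,\gamma,\gamma'$, take the spread path from $u'$ to $u''\gamma s\gamma'^{-1}$, where $u'$ and $u''$ have law $\mu$. Precede it by the word for $u'$, and follow it by the reversed word for $u''$. This is a random word $w$ for $\gamma s\gamma'^{-1}$. Read from right to left and started at $\gamma'$, it traces a path
\begin{equation}\label{eq:route}
\gamma'\longrightarrow u'\gamma'\longrightarrow u''\gamma s\longrightarrow\gamma s .
\end{equation}
Define block matrices
\[
M_s=\big(\sqrt{\mu(\gamma)\mu(\gamma')}\,\E b_w\big)_{\gamma,\gamma'},\qquad H=\big(\sqrt{\mu(\gamma)}\,h\theta(\gamma)\big)_\gamma,\quad\text{where } h=\E[b_u^*W\theta(u)].
\]
Write $h=cW+\eta_0$ with $\tau(W^*\eta_0)=0$. Both $|c-1|$ and $\|\eta_0\|_2$ are $O(T\varepsilon)$.

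Fix $\gamma$ and let $\gamma'$ have law $\mu$. The $\gamma$ entry of $M_sH$ is $\sqrt{\mu(\gamma)}\,\E[b_wh\theta(\gamma')]$. Every vertex of the first two legs of \eqref{eq:route} is $\lambda$-spread: on the first because $\gamma'$ is spread and independent of $u'$, and on the second by conditioning on $\gamma'$. By \eqref{eq:average}, $\eta_0$ contributes $O(T\lambda^{1/4}\varepsilon)$ to the expectation. For the term $cW$, telescope along these two legs using
\[
b_{s'}W\theta(g_{j-1})-W\theta(g_j)=\eta_{s'}\theta(g_j)\qquad\text{when }g_j=s'g_{j-1}.
\]
The main term is $c\,\E[b_{u''}^*W\theta(u''\gamma s)]=ch\theta(\gamma s)$. There are $O(T)$ error terms, one for each $j$ and $s'$, and each has the form \eqref{eq:average}. Hence
\begin{equation}\label{eq:MH}
\|M_sH-cH\theta(s)\|_2=O(T\lambda^{1/4}\varepsilon).
\end{equation}
The reverse of a route \eqref{eq:route}, translated by $s$, is a route of the same kind. So \eqref{eq:MH} also holds for $M_s^*$, and hence for $M_s'=(M_s+M_s^*)/2$.

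\emph{Step 3: The parameters.} Since $H^*H=\E[\theta(u)^*h^*h\theta(u)]$ and $u$ is spread, $H^*H$ is within $O(T\lambda\varepsilon)$ of the scalar $\|h\|_2^2$. Writing $H=W'|H|$ with $W'$ an isometry, we get $\|M_s'W'-cW'\theta(s)\|_2=O(T\lambda^{1/4}\varepsilon)$. The same holds with $c$ replaced by the real number $c_s=\tau(\theta(s)W'^*M_s'W')=1+O(T\varepsilon)$. Put $b_s'=M_s'/c_s$. By \eqref{eq:words}, $b'_s$ has norm at most $1+O(Td)$, has $2$-norm at most $1+\kappa+O(Td)$, and has degree at most $3TL$. Finally $W'$ is within $O(T\varepsilon)$ of $YW$, where $Y=(\sqrt{\mu(\gamma)}\,b_\gamma)_\gamma$ has norm at most $1+O(Td)$ and degree at most $TL$. So $\|W'-P_{3TL}W'\|_2\le\kappa+O(Td)$. Take $R$ to be a sufficiently large constant multiple of $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:approx}]
Fix $A>2B+4$, and $i$ with $2^i\ge4A$. Suppose we have an $(\varepsilon,\varepsilon,\kappa,L)$-model, with $\varepsilon$ small and $\varepsilon\le\kappa\le\kappa_0/2$. Apply Lemma~\ref{lem:round} $j$ times, where $j$ is maximal with $R^j\le\varepsilon^{-1/2}$. We get an
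\[
(R^A\varepsilon^{1+A/2},\ \sqrt\varepsilon,\ \kappa+2\sqrt\varepsilon,\ L/\sqrt\varepsilon)\text{-model }(W,b_s).
\]
To restore the norm bound, let $m=\lceil\log(1/\varepsilon)\rceil$ and $f(x)=x+(x-x^{2m+1})/2m$. This odd polynomial preserves $[-1,1]$, is $(1+1/2m)$-Lipschitz there, and satisfies $1-f(1-x)\le2mx^2$. Let $f_i$ be its $i$th iterate, $c=1/(1+\sqrt\varepsilon)$, and $a_s=f_i(cb_s)$. Applying the spectral theorem to the vectors $W(1\pm\theta(s))$ gives
\[
\|a_sW-W\theta(s)\|_2\le2\|b_sW-W\theta(s)\|_2+1-f_i(c)\le2R^A\varepsilon^{1+A/2}+(2m\sqrt\varepsilon)^{2^i}\le\varepsilon^{A/2}.
\]
Also $\|a_s\|_2\le(1+1/2m)^i\|b_s\|_2$ and $\deg f_i\le\varepsilon^{-1/2}$. So we have an $(\varepsilon^{A/2},0,\kappa+C/\log(1/\varepsilon),L/\varepsilon)$-model, where $C$ depends only on $A$.

Kaplansky's density theorem gives an $(\varepsilon_0,0,\varepsilon_0,L_0)$-model with $W=1$, for any $\varepsilon_0>0$. Iterate the above. The increments of $\kappa$ form a geometric series, so $\kappa$ stays below $\kappa_0/2<1/2$ if $\varepsilon_0$ is small. The $l$th model has error $\varepsilon_l=\varepsilon_0^{(A/2)^l}$ and degree at most $L_0\varepsilon_l^{-2/(A-2)}$. For large $l$ it is as required.
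\end{proof}

\section{Locating subgroups of proper support}\label{sec:local}

For $H\le G$, let $\mathcal B_H$ be the commutant of the right action of $N_0\otimes\vN(H)$ on $L^2(N)$, with its usual semifinite trace.

\begin{theorem}\label{thrm:local}
Let $D,U\subset X$ be non-empty proper clopen sets. Then $\mathcal B_{G_U}$ contains a non-zero projection of finite trace commuting with $\theta(G_D)$.
\end{theorem}

If this failed, then a product of $k$ commuting random generators would move a point of $X$ a distance proportional to $k$. We rule this out using the fact that a short element reads only a few digits.

\begin{proof}
Suppose not, so that $\theta(G_D)$ has no invariant vectors in $L^2(\mathcal B_{G_U})$. Let $y_0\in X$ have all digits $0$, and let $H$ be its stabilizer. The elements acting trivially near $y_0$ form an increasing union of conjugates of $G_U$, and the quotient of $H$ by this subgroup is $\Z^n$. So $\ell^2(G/H)$ is weakly contained in $\ell^2(G/G_U)$, and the $N$-bimodule $L^2(\mathcal B_H)\cong L^2(N)\otimes\ell^2(G/H)$ is weakly contained in $L^2(\mathcal B_{G_U})$. By property (T), the lazy random walk on a finite generating set $S_D$ of involutions of $G_D$ acts on $L^2(\mathcal B_H)$ with norm $\rho<1$. Fix $\delta>0$ with $2^{n\delta}\rho<1$.

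Take $L$ large and $W,a_s$ as in Theorem~\ref{thrm:approx}, with $B=17$, and put $k=\lceil L^{15}\rceil$. By Lemma~\ref{lem:short}(1) there are conjugates $S_1,\dots,S_k$ of $S_D$ with disjoint supports, whose elements have length $O(\log k)$. Choose independent uniform $s_i\in S_i$, and independent $\epsilon_i\in\{0,1\}$ with mean $p$. Let $\gamma_p=\prod s_i^{\epsilon_i}$.

The orbit $Y=Gy_0$ consists of the points with finitely many digits $1$. Let $\ell(y)\in\Z^n$ record the position of the last $1$ in each coordinate, or $0$ if there is none. A bounded function $f$ on $Y$ defines an element of $\mathcal B_H$, which multiplies $N_0\otimes g$ by $f(gy_0)$. Put
\[
\varphi(y)=\max\Big(0,1-\frac{\|\ell(y)\|_1}{\delta k}\Big),\qquad\Phi(\gamma)=\langle\varphi W\theta(\gamma),W\theta(\gamma)\rangle .
\]
Since $\|P_LW\|_2\ge1/2$ we have $\Phi(1)\ge1/5$. On the other hand,
\[
\Phi(\gamma)=\sum_y\varphi(y)\Tr\big(W^*1_yW\,\theta(\gamma)1_{y_0}\theta(\gamma)^*\big),
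\]
where $W^*1_yW$ and $1_{y_0}$ are positive contractions of trace $1$. So $\E\Phi(\gamma_{1/2})\le2^{n\delta k}\rho^k$, which tends to $0$ as $L\to\infty$. We will get a contradiction by showing that $\E\Phi(\gamma_{1/2})-\Phi(1)\to0$, uniformly in the choice of the $s_i$, which we now fix.

Multiplying the $a_s$ gives contractions $a_i$ of degree $O(L\log L)$ such that $a_iW$ and $a_i^*W$ are within $O(L^{-17}\log L)$ of $W\theta(s_i)$. Choose an integer $J$ with $L\le J=O(L\log L)$ such that every $g\in G$ of length at most twice this degree is canonical on $J$-bricks and changes $\ell$ by at most $J$ in the $1$-norm. Let $v_i$ be the self-adjoint part of $a_i^*[\varphi,a_i]$. Splitting $a_i$ into $2J+1$ contractions according to the change in $\|\ell\|_1$ shows that $\|v_i\|=O(J^2/k)$. Also
\begin{equation}\label{eq:velocity}
\Phi(s_i\gamma)-\Phi(\gamma)=\langle v_iW\theta(\gamma),W\theta(\gamma)\rangle+O(1/kJ).
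\end{equation}
Put $Z=\sum_i(p-\epsilon_i)v_i$. We claim that
\begin{equation}\label{eq:sup}
\E\sup_{\gamma\in G}|\langle ZW\theta(\gamma),W\theta(\gamma)\rangle|=O(1/J).
\end{equation}
Granting this, differentiation gives Russo's formula
\[
\frac{d}{dp}\E\Phi(\gamma_p)=\frac1{2p(1-p)}\,\E\sum_i(p-\epsilon_i)\big(\Phi(s_i\gamma_p)-\Phi(\gamma_p)\big).
\]
For $p\le1/2$ this is $O(1/pJ)$ by \eqref{eq:velocity} and \eqref{eq:sup}. It is also $O(J^2)$ by \eqref{eq:velocity} alone. Its integral over $[0,1/2]$ is therefore $O(J^{-1}\log J)$, which is the desired contradiction.

To prove \eqref{eq:sup}, let $K=J^4$. For a cube $Q\subset\Z^n$ of side $K$, let $Z_Q$ be the compression of $Z$ to $\ell^{-1}(Q)$. Tile $\Z^n$ by a uniformly random translate of the standard grid of such cubes. The difference between $Z$ and the sum of the $Z_Q$ over this tiling has norm $O(J^2)$, and is supported where $\ell$ is within $J$ of a wall of the grid. This happens at a given point with probability $O(J/K)$. Averaging over tilings and using Jensen's inequality, we get for every unit vector $\xi$
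\begin{equation}\label{eq:grid}
|\langle Z\xi,\xi\rangle|\le O(1/J)+\Big(\sum_Q\langle Z_Q^{2K}\xi,\xi\rangle\Big)^{1/2K}.
\end{equation}
Here the sum is over all cubes, of which only $O(k^n)$ have $Z_Q\ne0$.

Fix $Q$, with least corner $(c_j)$, and let $y\in\ell^{-1}(Q)$. If $c_j>J$, write $y_j=z_jt_j000\cdots$, where $t_j$ has length $c_j-J$ and ends in $1$, so that $J\le|z_j|<J+K$. Otherwise let $z_j=y_j$. Call $z$ the \emph{head} and $t$ the \emph{tail} of $y$. This identifies $\ell^{-1}(Q)$ with the set of pairs $(z,t)$, and there are at most $b=2^{n(J+K)}$ heads. Let $\chi_z$ be the indicator of the points with head $z$. The operators $(x\otimes g)\chi_z$, where $x\in M_r(N_0)$ and for some $z'$ we have $g(z,t)=(z',t)$ for all $t$, span a $*$-algebra $\mathcal A$. If $g$ is canonical on $J$-bricks then it does not alter tails, and $\ell(gy)$ depends only on the head of $y$. Hence $Z_Q\in\mathcal A$.

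For $R\in\mathcal A$ we have $\chi_zR\chi_z=R_z\chi_z$, where $R_z\in M_r(N)$ is supported on the subgroup fixing all points with head $z$. The range of $\chi_z$ is a multiple of the regular representation of that subgroup, so $R\mapsto R_z$ is well defined, positive, and contractive. Thus for $R\ge0$ we have $R\le b\sum_z\chi_zR\chi_z\le b\sum_zR_z$, and so
\[
\langle RW\theta(\gamma),W\theta(\gamma)\rangle\le b\sum_z\tau(W^*R_zW).
\]
The right side does not depend on $\gamma$, and is a linear functional of $R$ of norm at most $b^2$. When we expand $\E Z_Q^{2K}$, the terms in which some index occurs only once vanish, and at most $k^KK^{2K}$ terms remain. So the expected supremum of the last term of \eqref{eq:grid}, over $\xi=W\theta(\gamma)$, is at most
\[
\big(O(k^n)\,b^2\,k^KK^{2K}\big)^{1/2K}\,O(J^2/k)=O(J^6/\sqrt k)=O(1/J).
\]
This proves \eqref{eq:sup}.
\end{proof}

\section{Cloning and the comultiplication}\label{sec:cloning}

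From now on $\Lambda$ is ICC, $p\in M_r(\vN(\Lambda))$ is a projection of trace $t$, and $\alpha\colon\vN(G)\to pM_r(\vN(\Lambda))p$ is an isomorphism. Then $\theta=\Delta\circ\alpha$ is an irreducible homomorphism from $G$ to the unitary group of
\[
N=\Delta(p)M_r(\vN(\Lambda)\otimes\vN(\Lambda))\Delta(p).
\]
Identify $\vN(\Lambda)$ with an amplification $qM_{r'}(\vN(G))q$, acting on $\cK=q(\C^{r'}\otimes\ell^2(G))$. This makes $N$ a corner of a matrix algebra over $\vN(G\times G)$. It acts on $\cH=\Delta(p)(\C^r\otimes\cK\otimes\cK)$ as the commutant of the right action of $G\times G$.

\subsection{Putting commuting subgroups in product position}

For $K\le G$ and $H\le G\times G$, consider the algebra of operators on $\cH$ commuting with $\theta(K)$ and with the right action of $H$. Let $z(K,H)$ be the join of its projections whose range has finite dimension over $\vN(H)$. This is a central projection of that algebra. It decreases in $K$, and is equivariant under conjugation of $K$ and of $H$. Such projections were used in \cite{hpv,cfs}. If $H$ is ICC, each of these finite dimensional submodules is generated by a finite row of vectors $\xi$ with $\theta(g)\xi=\xi\phi(g)$, where $\phi$ is a homomorphism from $K$ to the unitary group of an amplification of $\vN(H)$.

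For finite $F\subset G\times G$, let $P_{FH}$ project onto the vectors supported on $FH$.

\begin{lemma}\label{lem:z}
A vector $\xi$ lies in the range of $z(K,H)$ if and only if $\sup_{g\in K}\|(1-P_{FH})\theta(g)\xi\|\to0$ as $F$ grows. Moreover $z(K,H)z(K,H')=z(K,H\cap H')$.
\end{lemma}

\begin{proof}
Put $z=z(K,H)$. If $\xi$ is a bounded vector in the range of one of the projections $e$ defining $z$, then $\|(1-P_{FH})\theta(g)\xi\|^2\le C_\xi\Tr(e(1-P_{FH}))$, which tends to $0$. This gives the forward implication. Extend the invariant mean on weakly almost periodic functions to a state $\mathsf m$ on $\ell^\infty(K)$, and let $T_F=\mathsf m(\theta(g)^*P_{FH}\theta(g))$. This is a positive contraction of finite trace commuting with $\theta(K)$ and $H$, so $T_F\le z$. By the forward implication $T_F$ increases to $z$, which gives the converse. It also follows that $\mathsf m\|\theta(g)z\xi-P_{FH}\theta(g)\xi\|^2\to0$ for all $\xi$. Applying this twice proves the last claim, since $FH\cap F'H'$ is a finite union of cosets of $H\cap H'$.
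\end{proof}

By a \emph{pair} we mean an ordered pair of disjoint non-empty clopen sets whose union is not $X$. The group $G$ is transitive on pairs.

\begin{lemma}\label{lem:pairs}
Suppose non-zero projections $f(D_0,D_1)\in N$ are assigned to pairs, equivariantly with respect to $\theta$, and decrease as the $D_i$ grow. Then they all equal $1$.
\end{lemma}

\begin{proof}
They have the same trace, so nested pairs give equal projections. Any two pairs can be shrunk so as to lie inside a common pair. Hence $f$ is constant, and so commutes with $\theta(G)$.
\end{proof}

Fix a pair $(U_0,U_1)$, and put $H_i=G_{U_i}\times G_{U_i}$.

\begin{proposition}\label{prop:product}
Let $(D_0,D_1)$ be a pair and $K_i=G_{D_i}$. There are homomorphisms $\phi_i^l$ from $K_i$ to unitary groups of amplifications of $\vN(H_i)$, and partial isometries $v_l$ over $\vN(G\times G)$, such that $\sum_lv_lv_l^*=1_N$ and
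\begin{equation}\label{eq:product}
\theta(ab)v_l=v_l\big(\phi_0^l(a)\otimes\phi_1^l(b)\big)\qquad(a\in K_0,\ b\in K_1).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1.} For $U$ non-empty, proper, and clopen, let $z(U)$ be the join of the $z(G_D,G\times G_U)$ over all non-empty $D$. We claim that $z(U)=1$. The unit of $N$ is equivalent to a projection in the first tensor factor, so $N\cong N_0\otimes\vN(G)$, and Theorem~\ref{thrm:local} gives $z(U)\ne0$.

The projection $z(U)$ lies in the algebra $\mathcal C$ of operators commuting with $\theta(G)$ and the right action of $G\times1$. Commutants are unchanged by amplification, so $\mathcal C$ is the algebra of operators on $\ell^2(\Lambda)\otimes\cK$ commuting with $\Delta(\Lambda)$ on the left and $\Lambda\times1$ on the right. The compression of such an operator to $\delta_1\otimes\cK$ commutes with the left action of $\Lambda$. So compression is a conditional expectation $E$ from $\mathcal C$ onto the right copy of $1\otimes\vN(G)$. It is faithful, since the right $\Lambda$-translates of $\delta_1\otimes\cK$ span the space.

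Now $E(z(U))$ commutes with $G_U\times G_{X\setminus U}$. This subgroup has trivial centralizer and no proper subgroups of finite index, so it is relatively ICC. Hence $E(z(U))$ is a scalar, and by conjugacy it does not depend on $U$. Since $z(U)$ increases with $U$ and $E$ is faithful, $z(U)$ does not depend on $U$ either. So it commutes with the right action of $G\times G$, lies in $N$, and equals $1$ by irreducibility.

\emph{Step 2.} Let $K=K_0K_1$, $R_i=G\times G_{U_i}$, and $R=R_0R_1$. The projections $z(K_i,R_i)$ commute with $\theta(K)$ and $R$, and so with each other. Let $z_R$ be their product. By Step~1, $z(G_{D},R_0)z(G_{D'},R_1)\ne0$ for some $D,D'$, and this persists when we shrink $D,D'$ to a pair. So $z_R\ne0$ for every pair. Define $L_i=G_{U_i}\times G$, $L$, and $z_L$ in the same way. Since $\Delta$ is invariant under the flip, $z_L\ne0$ too.

By Lemma~\ref{lem:pairs}, the right translates of the range of $z_R$ span $\cH$. But $z_R$ commutes with $G\times1$, and $z_L$ commutes with $1\times G$. Hence $z_Rz_L\ne0$.

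The range of $z_R$ is generated over $\vN(R_0)$ by rows $\xi$ with $\theta(a)\xi=\xi\phi(a)$ for $a\in K_0$, where $\phi$ takes values over $\vN(R_0)$. Then $\theta(ab)\xi=\theta(b)\xi\phi(a)$ for $b\in K_1$, so Lemma~\ref{lem:z} gives $z_R\le z(K,R)$. Likewise $z_L\le z(K,L)$. Put $H=R\cap L=H_0\times H_1$ and $Z=z(K,H)$, so that $z_Rz_L=z_RZz_L$. Since $Z\le z(K_i,H)$, we have $Zz(K_i,R_i)=Zz(K_i,H\cap R_i)$, and similarly for $L_i$. The projections $Z$, $z(K_i,H\cap R_i)$, and $z(K_i,H\cap L_i)$ are central in the commutant of $\theta(K)$ and $H$. Lemma~\ref{lem:z} now yields
\[
0\ne z_Rz_L=Z\,z(K_0,H_0)\,z(K_1,H_1).
\]

\emph{Step 3.} Let $\cH'\ne0$ be the range of $z(K_0,H_0)z(K_1,H_1)$. Choose $\phi_0$ over $\vN(H_0)$ such that $\theta(a)\xi=\xi\phi_0(a)$, $a\in K_0$, has a non-zero solution among rows with entries in $\cH'$. The space of all such solutions is invariant under $\theta(K_1)$ and $H_1$, and lies in a multiple of the range of $z(K_1,H_1)$. So it contains a non-zero $\theta(K_1)$-invariant submodule of finite dimension over $\vN(H_1)$. A generating row of this submodule is a non-zero $L^2$ solution of \eqref{eq:product}, and its polar part is a partial isometry solving \eqref{eq:product}.

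By Lemma~\ref{lem:pairs}, the range projections of all such partial isometries have join $1$. Take a maximal family with orthogonal ranges. The complement of their sum commutes with $\theta(K)$, so if it were non-zero, multiplying a suitable solution by it would contradict maximality.
\end{proof}

\subsection{Cloned subgroups are sparse}

\begin{proposition}\label{prop:sparse}
For every brick $B$ and every $j$, the set $\alpha(V_j^B)$ is sparse.
\end{proposition}

\begin{proof}
By \eqref{eq:clone} and Lemma~\ref{lem:sparse} we may assume $B\ne X$. It suffices to show that $\theta(V_j^B)$ is sparse over $G\times G$. Indeed, it then has bounded rank over $\vN(G)\otimes\vN(G)$, hence over $\vN(\Lambda)\otimes\vN(\Lambda)$, and Lemma~\ref{lem:sparse} applies.

Fix a free ultrafilter $\omega$ and a sequence $\nu=(\nu_k)$ of reals with $\nu_k\ge1$. In the ultrapower of a space $\C^d\otimes\ell^2(\Gamma)$, let $P^\nu$ project onto the closure of the sequences whose $k$th term is supported on $O(\nu_k)$ elements of $\Gamma$. For a sequence $x=(x_k)$ of unitaries in an amplification of $\vN(\Gamma)$, define a positive contraction $\Pi_\nu(x)$ by
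\[
\langle\Pi_\nu(x)\xi,\xi\rangle=\|P^\nu(x_k\xi)_k\|^2 .
\]
It commutes with right translations, so it is a matrix over $\vN(\Gamma)$. It does not change if we enlarge $\Gamma$. We need three further properties.

(a) If $x_kv=vy_k$ for all $k$, then $\Pi_\nu(x)v=v\Pi_\nu(y)$. Indeed, $P^\nu$ commutes with finitely supported matrices. Approximating $v$ in $\|\cdot\|_2$ by these, we get $\langle P^\nu vy_k\xi,x_k\eta\rangle=\langle P^\nu y_k\xi,v^*x_k\eta\rangle$ for bounded vectors $\xi,\eta$, and $v^*x_k=y_kv^*$.

(b) $\Pi_\nu(x\otimes y)\le\Pi_\nu(x)\otimes\Pi_\nu(y)$. This holds because a finite subset of a direct product lies in the product of its two projections, which are no larger than it.

(c) $\Pi_{\nu^2}(x\otimes y)$ vanishes on $\ker\Pi_\nu(x)\otimes\ker\Pi_\nu(y)$. Indeed, a subset of a direct product with $O(\nu_k^2)$ elements has only $O(\nu_k)$ rows containing more than $\nu_k$ elements. For $\xi,\eta$ in the two kernels, these rows carry none of the mass of $x_k\xi\otimes y_k\eta$ in the limit because of $\xi$, and the rest of the subset carries none because of $\eta$.

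Now halve $B=D_0\sqcup D_1$ in a coordinate other than $j$. Let $q_k\in V_j$ be any sequence, and put $x_k=\theta(q_k^{D_0})$ and $y_k=\theta(q_k^{D_1})$. By \eqref{eq:clone}, $x_ky_k=\theta(q_k^B)$, so $x$, $y$, and $xy$ are conjugate by fixed unitaries. By (a), the operators $\Pi_\nu$ of these three sequences have the same normalized trace $f(\nu)$. Explicitly, $f(\nu)$ is the limiting proportion of $\|x_k\|_2^2$ that can be captured by $O(\nu_k)$ group elements.

Use the partial isometries of Proposition~\ref{prop:product}. By (a) and (b),
\[
f(\nu)=\tau(\Pi_\nu(xy))\le\tau(\Pi_\nu(x)\Pi_\nu(y)).
\]
By (a) again, $\Pi_\nu(x)$ commutes with $\theta(G_{X\setminus D_0})$ and $\Pi_\nu(y)$ commutes with $\theta(G_{X\setminus D_1})$. Lemma~\ref{lem:proj}, applied to conjugation on $L^2(N)$, shows that the right side is $f(\nu)^2$. Hence $f(\nu)\in\{0,1\}$. If $f(\nu)=0$, then by (a) each $v_l^*v_l$ lies under the tensor product of the kernels in (c), taken for $\phi_0^l(q_k^{D_0})$ and $\phi_1^l(q_k^{D_1})$. So $f(\nu)=0$ implies $f(\nu^2)=0$.

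If $\theta(V_j^B)$ is not sparse, we can choose the $q_k$ with $f(1)<1$, and so $f(1)=0$. Let $\nu_k^2$ be the least number of group elements carrying half of $\|x_k\|_2^2$. Then $\nu_k\to\infty$ along $\omega$, so $f(\nu)\le1/2\le f(\nu^2)$. The first inequality forces $f(\nu)=0$, and hence $f(\nu^2)=0$, a contradiction.
\end{proof}

\section{Superrigidity}\label{sec:main}

It remains to pass from the subgroups $V_j^B$ to the group they generate.

\begin{theorem}\label{thrm:main}
Let $n\ge2$, let $\Lambda$ be a countable ICC group, let $t>0$, and let $\alpha\colon\vN(nV)\to\vN(\Lambda)^t$ be a $*$-isomorphism. Then $t=1$, and there are a group isomorphism $\delta\colon nV\to\Lambda$ and a unitary $w\in\vN(\Lambda)$ with $\alpha(g)=w\delta(g)w^*$ for all $g\in nV$. In particular $nV$ is W$^*$-superrigid.
\end{theorem}

\begin{proof}
Let $x\mapsto\overline x$ conjugate all Fourier coefficients of a matrix over $\vN(\Lambda)$, and put $\beta(g)=\alpha(g)\otimes\alpha(g)\otimes\overline{\alpha(g)}$. Consider the unitary representation
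\[
\sigma(g)\xi=\Delta_3(\alpha(g))\,\xi\,\beta(g)^*
\]
on the $r\times r^3$ matrices $\xi$ over $\ell^2(\Lambda^3)$ with $\xi=\Delta_3(p)\xi\beta(1)$. Let $I(K)$ be the space of $K$-invariant vectors. We record two facts.

First, $I(K)\ne0$ if $\alpha(K)$ is sparse. Let $\xi_0$ be the scalar matrix with entries $1$ in the positions $(i,(i,i,i))$ and $0$ elsewhere, and let $\xi=\Delta_3(p)\xi_0\beta(1)$. Then
\[
\langle\sigma(g)\xi,\xi\rangle=\sum_{i,j}\sum_{h\in\Lambda}\big|\widehat{\alpha(g)_{ij}}(h)\big|^4 .
\]
This is bounded below on $K$, so the vector of least norm in the closed convex hull of $\sigma(K)\xi$ is non-zero.

Second, $\dim I(K)\le t^{-2}$ if $K$ is relatively ICC in $G$. The corner with unit $\beta(1)$ is isomorphic to $\vN(G^3)$, with $\beta$ corresponding to the diagonal. So $\xi^*\eta$ is a multiple of $\beta(1)$ for all $\xi,\eta\in I(K)$. An orthogonal family in $I(K)$ therefore gives partial isometries with initial projection $\beta(1)$, of trace $t^3$, and with orthogonal ranges under $\Delta_3(p)$, of trace $t$.

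For a partition $\cP$ into bricks, let $K_\cP=\prod_{B\in\cP}\prod_jV_j^B$, a direct product of copies of $V$. By Proposition~\ref{prop:sparse} and Lemma~\ref{lem:sparse}, $I(K_\cP)\ne0$. Let $\mathcal F$ be the family of subgroups of $K_\cP$ obtained by replacing each factor $V$ with the stabilizer of all parts of some clopen partition of $\Can$. Each $K\in\mathcal F$ is again a product of copies of $V$, so has no proper subgroup of finite index. Its centralizer in $G$ is trivial, because the supports of its elements separate points. Hence $K$ is relatively ICC. As $\mathcal F$ is closed under finite intersections and conjugation, $\bigcup_{K\in\mathcal F}I(K)$ is a finite dimensional representation of $K_\cP$, and is therefore trivial. So $I(K)=I(K_\cP)$ for all $K\in\mathcal F$.

If $\cP'$ is obtained by halving a brick of $\cP$, then $K_{\cP'}$ contains a member of $\mathcal F$ by \eqref{eq:clone}, so $I(K_{\cP'})\subseteq I(K_\cP)$. Every $\cP$ can be refined by halvings to the partition into $m$-bricks, for all large $m$. The non-zero finite dimensional spaces $I(K_\cP)$ thus have a common vector $\xi\ne0$, which is $G$-invariant by Observation~\ref{obs:gen}.

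Both $\xi^*\xi$ and $\xi\xi^*$ are scalar in their corners, the latter because $\Lambda$ is ICC. So $t^3=t$, whence $t=1$, and we may assume $r=1$ and $p=1$. After scaling, $\xi$ is a unitary with $\Delta_3(\alpha(g))=\xi\beta(g)\xi^*$ for all $g$. By Lemma~\ref{lem:sparse}, $\alpha(G)$ is sparse. Now Citation~\ref{cit:ipv} applies, and the character is trivial since $G$ is perfect. Finally, any group whose von Neumann algebra is a factor is ICC, so $nV$ is W$^*$-superrigid.
\end{proof}

\begin{corollary}\label{cor:main}
No two of the factors $\vN(nV)$, $n\ge1$, are stably isomorphic. For $n\ge2$, the fundamental group of $\vN(nV)$ is trivial, $\Out(\vN(nV))\cong\Out(V)\wr S_n$, and any countable group with the same reduced C$^*$-algebra as $nV$ is isomorphic to $nV$.
\end{corollary}

\begin{proof}
The first two claims follow from Theorem~\ref{thrm:main} and the non-isomorphism of the groups \cite{bleak}. The theorem also shows that $\Out(G)\to\Out(\vN(G))$ is onto. If an automorphism of $G$ is implemented by a unitary, then any element in the Fourier support of that unitary implements it on a subgroup of finite index, hence on $G$. So the map is injective, and $\Out(G)\cong\Out(V)\wr S_n$ by Elliott \cite{elliott}. Finally, $G$ has trivial amenable radical, so $C_r^*(G)$ has a unique trace \cite{bkko}. An isomorphism $C_r^*(G)\cong C_r^*(\Lambda)$ therefore extends to the von Neumann algebras.
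\end{proof}

\section{Questions}\label{sec:questions}

We end with two problems that our methods do not settle.

\begin{question}[Embeddings?]
Can $\vN(nV)$ embed into $\vN(mV)$ when $n>m\ge2$? For the groups the answer is no \cite{mattebon}. Sections~\ref{sec:approx} and~\ref{sec:local} treat arbitrary irreducible homomorphisms, but Step~1 of Proposition~\ref{prop:product} uses the comultiplication.
\end{question}

\begin{question}[Twisted Brin--Thompson groups?]
Are the finitely generated twisted Brin--Thompson groups on infinitely many coordinates W$^*$-superrigid? They satisfy the cloning relation, but the count of heads in the proof of Theorem~\ref{thrm:local} needs the number of coordinates to be finite.
\end{question}

\end{document}
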